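# Lacunary directions and convex differentiation bases in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal operator of a homothecy invariant family of convex sets in $\mathbb R^n$ is bounded on $L^p$ either for every $1<p<\infty$ or for none. In particular, every homothecy invariant convex density basis differentiates $L^p$ for all $p>1$. We also prove that a directional maximal operator in $\mathbb R^n$ is bounded if and only if its directions are lacunary in the sense of Parcet and Rogers, which answers their question. Finally, we show that for $n\ge3$ it is not enough that all planar projections of the directions be uniformly lacunary.

## 1. Introduction

### 1.1. Previous results

Let $n\ge2$. For $\Omega\subset\mathbb S^{n-1}$ put
$$M_\Omega f(x)=\sup_{\omega\in\Omega,\ r>0}\frac1{2r}\int_{-r}^r|f(x-t\omega)|\,dt .$$
Let $\mathsf{Max}_p(n)$ be the class of sets $\Omega$ for which $M_\Omega$ is bounded on $L^p(\mathbb R^n)$.

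Extending work of Nagel–Stein–Wainger [NSW], Sjögren–Sjölin [SS] and Carbery [C], Parcet and Rogers [PR] introduced the following notion. Take an orthonormal basis $u_1,\dots,u_k$ of a subspace containing $\Omega$. For each pair $\sigma=(a,b)$ with $1\le a<b\le k$, take a sequence with $0<\theta_{\sigma,i+1}\le\lambda\theta_{\sigma,i}$, where $\lambda<1$. The *segments* of $\Omega$ are
$$\Omega_{\sigma,i}=\Big\{\omega\in\Omega:\ \theta_{\sigma,i+1}<\Big|\frac{\omega\cdot u_b}{\omega\cdot u_a}\Big|\le\theta_{\sigma,i}\Big\}\quad(i\in\mathbb Z),\qquad \Omega_{\sigma,\infty}=\Omega\cap(u_a^\perp\cup u_b^\perp).$$
A set with at most one direction is *lacunary of order $0$*. A set $\Omega$ is *lacunary of order at most $L$* if, for some orthonormal basis of $\operatorname{span}\Omega$ and some such sequences, all segments are lacunary of order at most $L-1$. The same $\lambda$ is used throughout. The class $\mathsf{Lac}(n)$ consists of finite unions of sets of finite order.

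A *shadow* of $\Omega$ is its normalised orthogonal projection onto a two-dimensional subspace. The class $\mathsf{Lsh}(n)$ consists of the sets whose shadows all lie in $\mathsf{Lac}(2)$, with $\lambda$, the order and the number of pieces uniform. Parcet and Rogers proved
$$\mathsf{Lac}(n)\subset\mathsf{Max}_p(n)\subset\mathsf{Lsh}(n),\qquad 1<p<\infty. \tag{1.1}$$
They also described $\mathsf{Max}_p(n)$ by a recursive condition involving the operator norms themselves. For $n\ge3$ they left open whether $\mathsf{Max}_p(n)=\mathsf{Lac}(n)$, and even whether $\mathsf{Max}_p(n)$ depends on $p$. They suggested that all three classes might coincide.

In the plane, the necessity of lacunarity was asserted by Bateman [B], following Bateman–Katz [BK]. Hagelstein, Radillo-Murguia and Stokolos [HRS] found a gap in the proof, and Kroc, Lee and Pramanik [KLP] recently gave a corrected planar theorem.

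An earlier preprint [KP] announced a characterisation in all dimensions by a different condition: uniform lacunarity of the one-dimensional projections of hyperplane sections of the cone over $\Omega$. These projections are shadows read in affine coordinates. Theorem C below shows that such a condition is not sufficient when $n\ge3$.

There is a parallel problem in differentiation theory. Let $\mathcal U$ be a family of nonempty bounded open convex sets, invariant under translations and positive dilations, and put
$$M^*_{\mathcal U}f(x)=\sup_{x\in U\in\mathcal U}\frac1{|U|}\int_U|f|.$$
The family is a *density basis* if it differentiates the indicator function of every measurable set. Hagelstein and Stokolos [HS1] proved that $M^*_{\mathcal U}$ is then bounded on $L^p$ for sufficiently large $p$, depending on $\mathcal U$. For $n=2$ they obtained all $p>1$ [HS2]; see also Gauvan [Ga].

### 1.2. New results

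**Theorem A.** *For $\mathcal U$ as above, in any dimension, the following are equivalent.*

1. *$\mathcal U$ is a density basis.*
2. *$M^*_{\mathcal U}$ is bounded on $L^p$ for some $1<p<\infty$.*
3. *$M^*_{\mathcal U}$ is bounded on $L^p$ for every $1<p<\infty$.*
4. *$\mathcal U$ differentiates $L^p_{\rm loc}$ for every $p>1$.*

**Theorem B.** *$\mathsf{Max}_p(n)=\mathsf{Lac}(n)$ for all $n\ge2$ and $1<p<\infty$.*

**Theorem C.** *For every $n\ge3$ there is a countable $\Omega\in\mathsf{Lsh}(n)$ such that $M_\Omega$ is unbounded on $L^p(\mathbb R^n)$ for every $1<p<\infty$.*

All three rest on one criterion. A *body* is a compact convex set $B=-B\ne\{0\}$ in $\mathbb R^n$, of any dimension. Let $\mu_B$ be normalised Lebesgue measure on $B$ within its span. For a family $\mathcal B$ of bodies put
$$M_{\mathcal B}f=\sup_{B\in\mathcal B,\ r>0}|f|*\mu_{rB}.$$
We write $\|M_{\mathcal B}\|_p$ for the $L^p$ operator norm on $C_c(\mathbb R^n)$. It is the supremum of the norms for finite subfamilies. We identify a direction $\omega$ with the body $[-\omega,\omega]$.

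A *form* is a real linear functional, and $\|\ell\|_B=\max_B|\ell|$.

**Definition.** Let $N\ge2$. An *$N$-tree* in $\mathcal B$ consists of bodies $B_t\in\mathcal B$ for $t\in\{0,1\}^N$, a form $m$, and forms $\ell_v$ indexed by the binary words $v$ of length less than $N$, such that
$$\|\ell_v-i\,m\|_{B_t}<\tfrac1N\|m\|_{B_t}\qquad\text{whenever $t$ begins with $vi$},\quad i\in\{0,1\}. \tag{1.2}$$

For directions, this says that $\ell_v/m$ is close to $0$ on the left descendants of $v$ and close to $1$ on the right ones. The numerator may change with $v$, so a tree need not be visible in any single shadow.

**Theorem D.** *Let $1<p<\infty$. If $\mathcal B$ contains an $N$-tree, then $\|M_{\mathcal B}\|_p\ge c_n(\log N)^{1/p}$. If it contains no $N$-tree, then $\|M_{\mathcal B}\|_p\le C(n,p,N)$.*

We do not claim sharp constants or endpoint estimates. The proofs do not use the planar results quoted above.

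### 1.3. Method

Our starting point is an idea of Córdoba and Rogers [CR, Lemma 3.2]. To bound the maximal operator that controls their conic multiplier, they apply the localisation principle of [PR] repeatedly. Between applications they change the basis, so that the lacunarity becomes visible in every pair of coordinates. Their bases come from the geometry of the cone.

We show in Section 4 that suitable bases exist for every family without an $N$-tree. This is the main step. Section 2 builds Kakeya sets from trees, and Section 3 extends the localisation principle to convex bodies. Sections 5–7 deduce the theorems.

For linearly independent forms $e_1,\dots,e_k$ and $d\in\mathbb R^k$, write $d\cdot e=\sum_jd_je_j$ and $b_j=b_j(B)=\|e_j\|_B$. The *cancellation families* of $\mathcal B$ are
$$Z_\eta(d)=\Big\{B\in\mathcal B:\ \|d\cdot e\|_B<\eta\max_j|d_j|b_j\Big\}. \tag{1.3}$$
They will play the role of the segments.

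## 2. Trees produce Kakeya sets

The use of percolation on a tree comes from [BK, B].

**Proposition 2.1.** *If $\mathcal B$ contains an $N$-tree $(B_t)$, there are numbers $r_t>0$ and a bounded Borel set $E'$ such that*
$$\Big|\Big\{\max_t\,\mathbf 1_{E'}*\mu_{r_tB_t}\ge8^{-n}\Big\}\Big|>2^{-n-6}(\log N)\,|E'|.$$

*Proof.* Put $\varepsilon=1/N$. Dilate each body so that $\|m\|_{B_t}=1$, and choose $\omega_t\in B_t$ with $m(\omega_t)=1$. After a linear change of variables, $m(x)=x_1$. Let $H=\ker m$.

Let $\theta_v$ be independent and uniform in $\mathbb R/\mathbb Z$, and put $J_0=[0,\frac12)$, $J_1=[\frac12,1)$. Define the random Borel sets
$$Y_t=\{y\in H:\ \theta_v+\ell_v(y)/4\in J_i\text{ whenever $t$ begins with }vi\},$$
$$E=\{\tfrac12\le m\le1\}\cap\bigcup_t(Y_t+B_t),\qquad F=\bigcup_t\big(Y_t+[0,1]\omega_t\big).$$

Fix $x$ with $s=m(x)\in[0,1]$. The variables $\varphi_v=\theta_v+\ell_v(x)/4$ are independent and uniform. Suppose that $y\in H$, $x-y\in B_t$, and $t$ begins with $vi$. By (1.2),
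$$\operatorname{dist}\big(\varphi_v,\ \theta_v+\ell_v(y)/4+is/4\big)<\varepsilon/4. \tag{2.1}$$

Let $A_i^+$ be the arc $J_i+is/4$ lengthened by $\varepsilon/4$ at each end, and let $A_i^-$ be that arc shortened by the same amounts. Then
$$|A_i^\pm|=\frac{1\pm\varepsilon}2,\qquad |A_0^-\cap A_1^-|\le\frac s4\le|A_0^+\cap A_1^+|.$$
Call the edge from $v$ to $vi$ *$\pm$-open* if $\varphi_v\in A_i^\pm$. If $x\in E$, then (2.1) gives a $+$-open path from the root to a leaf. If there is a $-$-open path to a leaf $t$, then (2.1) gives $x-s\omega_t\in Y_t$, so $x\in F$.

Let $p_k^\pm$ be the probability of a $\pm$-open path of length $k$ from the root. Then $p_0^\pm=1$, and by independence
$$p_{k+1}^\pm=(1\pm\varepsilon)p_k^\pm-|A_0^\pm\cap A_1^\pm|\,(p_k^\pm)^2.$$
Since $\varepsilon\le\frac12$, it follows that
$$p_{k+1}^+\le\frac{(1+\varepsilon)p_k^+}{1+sp_k^+/8},\qquad p_{k+1}^-\ge\frac{(1-\varepsilon)p_k^-}{1+sp_k^-}.$$
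Take reciprocals and iterate, using $(1+\varepsilon)^N\le3$ and $(1-\varepsilon)^{-N}\le4$. This gives
$$\mathbb P(x\in E)\le\frac3{1+Ns/8},\qquad \mathbb P(x\in F)\ge\frac1{4(1+Ns)}.$$

Choose $r$ so that every $2B_t$ lies in the ball of radius $r$. Let $D$ be the centred ball of radius $r$ in $H$. Put $E'=E\cap([0,1]\times2D)$ and $F'=F\cap([0,1]\times D)$. Since $s\ge\frac12$ on $E$,
$$\mathbb E|E'|\le\frac{24\cdot2^{n-1}|D|}N,\qquad \mathbb E|F'|\ge\frac{|D|\log(1+N)}{4N}.$$
So some realisation has $|F'|>2^{-n-6}(\log N)|E'|$.

Finally, let $x=y+s\omega_t\in F'$ with $y\in Y_t$. The set $y+\frac34\omega_t+\frac14B_t$ lies in $y+B_t\subset x+2B_t$, and it also lies in $E'$. Hence $\mathbf 1_{E'}*\mu_{2B_t}(x)\ge8^{-n}$. ∎

## 3. Localisation for convex bodies

The next proposition extends [PR, Theorem A]. We use the frequency splitting of [NSW], the inclusion–exclusion of [PR], and a form of Christ's absorption argument (see [C, PR]).

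**Proposition 3.1.** *For every basis $e_1,\dots,e_n$ of forms, $0<\eta<1$ and $1<p<\infty$,*
$$\|M_{\mathcal B}\|_p\le C(n,p,\eta)\Big(1+\sup_{d\in\mathbb R^n}\|M_{Z_\eta(d)}\|_p\Big).$$

*Proof.* By a linear change of variables, take $e_j(x)=x_j$. Identify a frequency $\xi$ with the form $\xi\cdot e$. We may assume that $\mathcal B$ consists of the rational dilates of finitely many bodies. Then $\|M_{\mathcal B}\|_p<\infty$ by the Hardy–Littlewood theorem and Fubini's theorem.

Put $\gamma=\eta/(2n)$. Let $\mathcal M$ be the composition of the one-dimensional maximal operators in the $n$ coordinate directions.

*Smoothing.* Let $B$ have dimension $k$, and let $\mathbb D$ be the unit ball of $\mathbb R^k$. John's theorem gives a linear map $A$ with $A\mathbb D\subset B\subset\sqrt n\,A\mathbb D$. Fix a Schwartz function $\phi\ge0$ on $\mathbb R^k$ with $\phi\ge1$ on $\sqrt n\,\mathbb D$ and $\operatorname{supp}\widehat\phi\subset n^{-1/2}\mathbb D$. Let $\nu_B$ be the image of $\phi(u)\,du$ under $A$. Then
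$$\mu_B\le C\nu_B,\qquad |f|*\nu_B\le CM_{\{B\}}f,\qquad \operatorname{supp}\widehat{\nu_B}\subset\{\|\xi\|_B\le1\}.$$

Fix $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Let $P_B$ have multiplier $\psi_B(\xi)=\prod_j\psi(\gamma b_j\xi_j)$. Its kernel is a product of one-dimensional kernels bounded by $Cb_j^{-1}(1+|x_j|/b_j)^{-2}$, with a Dirac mass when $b_j=0$. Since $|(Au)_j|\le b_j|u|$, translation by $Au$ changes this bound by a factor at most $(1+|u|)^{2n}$. Therefore
$$|P_Bf|+|\nu_B*P_Bf|\le C\mathcal Mf. \tag{3.1}$$

*Angular multipliers.* Consider indices $\alpha=(i,d)$ with $d_i=1$ and all $d_j\in\{0\}\cup\pm(1+\gamma)^{\mathbb Z}$. Fix $\chi\in C_c^\infty((\frac12,4))$ equal to $1$ on $[1,2]$. Let $T_\alpha$ have multiplier
$$\kappa_\alpha(\xi)=\prod_{j\ne i,\ d_j\ne0}\chi\Big(\frac{\xi_j}{d_j\xi_i}\Big).$$
The supports have bounded overlap. Hence every signed sum $\kappa=\sum\pm\kappa_\alpha$ satisfies $|\xi^\beta\partial^\beta\kappa|\le C_\beta$ off the coordinate hyperplanes. By the Marcinkiewicz theorem [S, Chapter IV], these sums are uniformly bounded $L^p$ multipliers. Composing $s$ of them with independent signs and applying Khintchine's inequality gives
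$$\Big\|\Big(\sum_{\alpha_1,\dots,\alpha_s}|T_{\alpha_1}\cdots T_{\alpha_s}f|^2\Big)^{1/2}\Big\|_p\le C_s\|f\|_p. \tag{3.2}$$

Let $I(B)$ be the set of indices $(i,d)$ such that $B\in Z_\eta(d)$, $b_i>0$, and $\gamma b_i/2\le|d_j|b_j\le b_i$ whenever $d_j\ne0$. Its cardinality is at most some $s_0(n,\eta)$. We claim that
$$\widehat{\nu_B}\,(1-\psi_B)\prod_{\alpha\in I(B)}(1-\kappa_\alpha)=0\quad\text{a.e.} \tag{3.3}$$

Suppose that the first two factors are nonzero at $\xi$. Write $X=\max_jb_j|\xi_j|=b_i|\xi_i|$. Then $\|\xi\|_B\le1<\gamma X$. Put $d_j=0$ if $b_j|\xi_j|<\gamma X$. Otherwise choose the permitted $d_j$ with $1\le\xi_j/(d_j\xi_i)<1+\gamma$.

In both cases $b_j|\xi_j-d_j\xi_i|\le\gamma X$, and this difference vanishes for $j=i$. Hence
$$\|d\cdot e\|_B\le n\gamma X/|\xi_i|<\eta b_i.$$
So $\alpha=(i,d)$ belongs to $I(B)$, and $\kappa_\alpha(\xi)=1$. This proves (3.3).

*Absorption.* For each nonempty set $U$ of at most $s_0$ indices, put
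$$g_U=\mathcal M\Big(\prod_{\alpha\in U}T_\alpha f\Big),\qquad \mathcal Z_U=\{B\in\mathcal B:U\subset I(B)\}.$$
Each $\mathcal Z_U$ lies in some $Z_\eta(d)$. Expanding (3.3) and using (3.1), we obtain for $f\ge0$
$$M_{\mathcal B}f\le C\mathcal Mf+C\sup_UM_{\mathcal Z_U}g_U.$$

Let $W=(\sum_Ug_U^2)^{1/2}$. By (3.2) and the Fefferman–Stein inequality, which says that the Hardy–Littlewood operator is bounded on $L^p(\ell^2)$, we have $\|W\|_p\le C\|f\|_p$.

For $\tau>0$ write $g_U\le\tau W+g'_U$, where $g'_U=g_U\mathbf 1_{\{g_U>\tau W\}}$. At each point at most $\tau^{-2}$ of the $g_U'$ are nonzero, so $\sum_U(g'_U)^p\le\tau^{-2}W^p$. Bounding the supremum of the terms $M_{\mathcal Z_U}g'_U$ by their $\ell^p$ sum gives
$$\|M_{\mathcal B}\|_p\le C+C\tau\|M_{\mathcal B}\|_p+C\tau^{-2/p}\sup_d\|M_{Z_\eta(d)}\|_p.$$
Take $\tau=1/(2C)$. ∎

## 4. Choosing the basis

Given $\eta$ and $K$, define *depth* as follows. The empty family has depth $0$. A family has depth at most $L+1$ if, for some basis of forms, each of its cancellation families $Z_\eta(d)$ is a union of at most $K$ families of depth at most $L$.

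**Proposition 4.1.** *There are $\eta\in(0,1)$, $K$ and $L$, depending only on $n$ and $N$, such that every family with no $N$-tree has depth at most $L$.*

In this section no family contains an $N$-tree, and $\varepsilon=1/(4N)$.

### 4.1. Ranks

Fix independent forms $e_1,\dots,e_k$ and $\Lambda\ge1$. A form $m=d\cdot e$ is *balanced on $B$* if
$$\Lambda^{-1}\|m\|_B\le|d_j|b_j\le\Lambda\|m\|_B\qquad\text{whenever }d_j\ne0.$$
A *balanced tree of height $r$* consists of bodies $B_t$ for $t\in\{0,1\}^r$, and forms $\ell_v$ and $m_v\in\operatorname{span}(e_1,\dots,e_k)$ for the words $v$ of length less than $r$. Whenever $t$ begins with $vi$, we require that $m_v$ be balanced on $B_t$ and that
$$\|\ell_v-i\,m_v\|_{B_t}<\varepsilon\|m_v\|_{B_t}.$$
A single body is a balanced tree of height $0$.

**Lemma 4.2.** *The height of a balanced tree is bounded in terms of $n$, $N$ and $\Lambda$.*

*Proof.* We use a standard Ramsey fact. Colour with $Q$ colours the internal vertices of a complete binary tree of height at least $r_1+\dots+r_Q$. Then for some colour $c$ there is a copy of the tree of height $r_c$ whose internal vertices all have colour $c$. In a copy, leaves are leaves, and the two subtrees of a vertex lie below its respective children.

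To prove this, induct on $\sum r_c$; it is trivial if some $r_c=0$. If the root has colour $c$, apply the hypothesis to both halves with $r_c$ replaced by $r_c-1$. Either one half gives a tree of another colour, or the two resulting trees can be joined at the root.

Now take a very tall balanced tree. Colour $v$ by the support of the coefficient vector of $m_v$, and pass to a tall copy on which this support is a fixed set $G$. Let $d$ be the coefficient vector at the root of the copy. Rescale each pair $(\ell_v,m_v)$ so that
$$m_v=\sum_{j\in G}c_{vj}d_je_j,\qquad\max_j|c_{vj}|=1.$$
For a body $B$ of the copy lying below $v$, balance at $v$ and at the root gives
$$\|m_v\|_B\ge\Lambda^{-1}\min_{j\in G}|d_j|b_j\ge\Lambda^{-3}\max_{j\in G}|d_j|b_j.$$

Partition $[-1,1]^G$ into cubes of side at most $\varepsilon/(n\Lambda^3)$, and colour $v$ by the cube containing $(c_{vj})_j$. If the original height is large enough in terms of $n,N,\Lambda$, we get a copy of height $N$ and one form $m$ with $\|m-m_v\|_B\le\varepsilon\|m_v\|_B$ for all $B$ below $v$. For $B$ below $vi$,
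$$\|\ell_v-im\|_B<2\varepsilon\|m_v\|_B\le4\varepsilon\|m\|_B.$$
This is an $N$-tree, a contradiction. ∎

Starting from $\eta_1=\frac12$ and $K_1=0$, define
$$h_k=\frac{\varepsilon\eta_k}n,\qquad\Lambda_k=nh_k^{-n},\qquad\eta_{k+1}=\frac{h_k^n}{4n},\qquad K_{k+1}=n\big(2^{n^2}+2^nK_k\big).$$
Let $\rho_k(\mathcal C)$ be the greatest height of a balanced tree in $\mathcal C$, for the forms $e_1,\dots,e_k$ and the constant $\Lambda_k$. Put $\rho_k(\varnothing)=-1$. These ranks are analogues of Bateman's splitting number. They are monotone in $\mathcal C$, and by Lemma 4.2 they are less than some integer $R=R(n,N)$.

Let $\mathcal B\neq\varnothing$. A subfamily $\mathcal C$ is *$k$-small* in $\mathcal B$ if $\rho_j(\mathcal C)<\rho_j(\mathcal B)$ for some $j\le k$. Subfamilies of a $k$-small family are $k$-small.

The list $e_1,\dots,e_k$ is *adapted* to $\mathcal B$ if, for every $2\le s\le k$ and $d\in\mathbb R^s$, the family $Z_{\eta_s}(d)$ is a union of at most $K_s$ families that are $(s-1)$-small. Any single nonzero form is adapted. Note that $Z_{\eta_1}(d)$ is empty for $d\in\mathbb R^1$.

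### 4.2. The extension lemma

**Lemma 4.3.** *If $1\le k<n$, every adapted list $e_1,\dots,e_k$ extends to an adapted list $e_1,\dots,e_{k+1}$.*

*Proof.* Write $h=h_k$, and say *small* for $k$-small. Call a subfamily *heavy* if it is not a union of at most $2^{n^2}+2^nK_k$ small families.

Fix a form $\ell\notin\operatorname{span}(e_1,\dots,e_k)$. For $a\in\mathbb R^k$, $j\le k$ and $w>0$, put
$$S_j(a,w)=\{B\in\mathcal B:\ \|\ell-a\cdot e\|_B<wb_j\}.$$

**Claim.** *If $S_j(a,w)$ and $S_j(a',w')$ are heavy, then $|a_j-a'_j|\le h^{-n}\max(w,w')$.*

Suppose not. Put $d=a'-a$ and $\tau_l=\tau_l(B)=|d_l|b_l$. On both families $b_j>0$, so
$$0<\max(w,w')\,b_j<h^n\tau_j. \tag{4.1}$$

For $G\subset\{1,\dots,k\}$, let $d_G$ agree with $d$ on $G$ and vanish elsewhere. Remove all the families $Z_{\eta_k}(d_G)$; together they are covered by $2^nK_k$ small families. Sort the remaining bodies according to which of the inequalities $\tau_l\ge h\tau_{l'}$ hold. There are at most $2^{n^2}$ classes.

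By heaviness, there are families $\mathcal C\subset S_j(a,w)$ and $\mathcal C'\subset S_j(a',w')$, neither of them small, each contained in a single class.

Draw an arrow $l'\to l$ when $\tau_l\ge h\tau_{l'}$ holds on both $\mathcal C$ and $\mathcal C'$. Among the indices reachable from $j$, including $j$ itself, choose $i$ whose set $G$ of reachable indices is smallest. Then $i\in G$, no arrow leaves $G$, and all elements of $G$ are reachable from one another. Thus, on $\mathcal C\cup\mathcal C'$,
$$\tau_i\ge h^{n-1}\tau_j,\qquad\min_{l\in G}\tau_l\ge h^{n-1}\max_{l\in G}\tau_l. \tag{4.2}$$

Put $m=d_G\cdot e$. Since $Z_{\eta_k}(d_G)$ was removed,
$$\eta_k\max_{l\in G}\tau_l\le\|m\|_B\le n\max_{l\in G}\tau_l\qquad(B\in\mathcal C\cup\mathcal C'). \tag{4.3}$$
By (4.2) and (4.3), $m$ is balanced with constant $\Lambda_k$ on all these bodies.

If $l\notin G$, there is no arrow $i\to l$. Hence $\tau_l<h\tau_i$ holds throughout $\mathcal C$ or throughout $\mathcal C'$. Split the complement of $G$ into sets $I$ and $I'$, so that this inequality holds on $\mathcal C$ for $l\in I$ and on $\mathcal C'$ for $l\in I'$. Define
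$$\ell^*=\ell-a\cdot e-d_I\cdot e,\qquad\text{so that}\qquad\ell^*-m=\ell-a'\cdot e+d_{I'}\cdot e.$$
By (4.1)–(4.3), for $B\in\mathcal C$,
$$\|\ell^*\|_B<h^n\tau_j+(n-1)h\tau_i\le nh\tau_i=\varepsilon\eta_k\tau_i\le\varepsilon\|m\|_B.$$
In the same way, $\|\ell^*-m\|_B<\varepsilon\|m\|_B$ for $B\in\mathcal C'$.

Neither family is small, so each contains a balanced tree of height $\rho_k(\mathcal B)$. Join these trees at a root labelled $(\ell^*,m)$. The result is a balanced tree in $\mathcal B$ of height $\rho_k(\mathcal B)+1$. This contradiction proves the claim.

For fixed $j$, the claim shows that the compact intervals
$$[a_j-h^{-n}w,\ a_j+h^{-n}w],\qquad S_j(a,w)\text{ heavy},$$
intersect pairwise. They therefore have a common point $c_j$; take $c_j=0$ if there are no such intervals. Put
$$e_{k+1}=\ell-\sum_{j\le k}c_je_j.$$

We check that the new list is adapted. If the last coefficient of a vector in $\mathbb R^{k+1}$ vanishes, the required covering follows from the hypothesis, since $\eta_{k+1}\le\eta_k$. Otherwise normalise the vector to be $(d,1)$, with $d\in\mathbb R^k$.

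Let $B\in Z_{\eta_{k+1}}(d,1)$. Put $y=\ell-\sum_{j\le k}(c_j-d_j)e_j$ and $X=\max_{j\le k}|d_j|b_j$. Since $b_{k+1}\le\|y\|_B+nX$,
$$\|y\|_B<\eta_{k+1}(\|y\|_B+nX),\qquad\text{and hence}\qquad\|y\|_B<\tfrac12h^nX.$$
So $B\in S_j(c-d,\frac12h^n|d_j|)$ for some $j$ with $d_j\ne0$. The interval associated with this family has centre $c_j-d_j$ and radius $|d_j|/2$. It misses $c_j$, so the family is not heavy.

Thus $Z_{\eta_{k+1}}(d,1)$ is a union of at most $K_{k+1}$ small families. ∎

### 4.3. Proof of Proposition 4.1

Take $\eta=\eta_n$ and $K=K_n$. By Lemma 4.3, every nonempty family has an adapted basis. Associate with the family and this basis the vector
$$(\rho_1(\mathcal B),\dots,\rho_{n-1}(\mathcal B))\in\{0,\dots,R-1\}^{n-1}.$$
We show by induction that, if this vector is the $L$-th in lexicographic order, then $\mathcal B$ has depth at most $L$.

Each $Z_\eta(d)$ is a union of at most $K$ families that are $(n-1)$-small. Let $\mathcal C$ be a nonempty one, and let $j$ be the least index with $\rho_j(\mathcal C)<\rho_j(\mathcal B)$.

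Adaptedness of $e_1,\dots,e_j$ involves only $\rho_1,\dots,\rho_{j-1}$, which agree on $\mathcal C$ and $\mathcal B$. Intersecting the coverings with $\mathcal C$ therefore shows that $e_1,\dots,e_j$ is adapted to $\mathcal C$. Extend it to a basis adapted to $\mathcal C$.

The new rank vector has the same first $j-1$ entries and a smaller $j$-th entry. By induction, $\mathcal C$ has depth at most $L-1$. (For $L=1$ this shows that no nonempty $\mathcal C$ occurs.) Hence every family has depth at most $R^{n-1}$. ∎

## 5. Proofs of Theorems D and A

The lower bound in Theorem D follows from Proposition 2.1. Only finitely many convolution operators appear there, so a bound on $C_c$ extends to $\mathbf 1_{E'}$.

For the upper bound, Proposition 3.1 shows that families of depth at most $L$ have norm at most $A_L$, where $A_0=0$ and $A_{L+1}=C(1+KA_L)$. Now apply Proposition 4.1. This proves Theorem D. ∎

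For Theorem A, let $\mathcal B=\{\overline{U-U}:U\in\mathcal U\}$. If $z=(a-b)/2$ with $a,b\in U$, then $U\cap(U+z)\supset(a+U)/2$. Therefore
$$\mathbf 1_U*\mathbf 1_{-U}\ge2^{-n}|U|\,\mathbf 1_{(U-U)/2}.$$
Integrating gives $|U-U|\le4^n|U|$. Since $U\subset x+(U-U)$ for $x\in U$, we get $M^*_{\mathcal U}f\le4^nM_{\mathcal B}f$.

Conversely, $|U|^{-2}\mathbf 1_U*\mathbf 1_{-U}*|f|(x)$ is an average of means of $|f|$ over translates of $U$ containing $x$. The same inequality thus gives $M_{\mathcal B}f\le4^nM^*_{\mathcal U}f$.

The Busemann–Feller theorem [Gu, Chapter III] states that a homothecy invariant density basis satisfies
$$|\{M^*_{\mathcal U}\mathbf 1_E>\alpha\}|\le C_\alpha|E|$$
for every $0<\alpha<1$ and every bounded measurable $E$. So, by Proposition 2.1, condition (1) implies that $\mathcal B$ has no $N$-tree for large $N$. Theorem D then gives (3).

Boundedness on $L^p$ implies differentiation of $L^p_{\rm loc}$, by approximation with continuous functions. Hence (3)⇒(2)⇒(1) and (3)⇒(4)⇒(1). ∎

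## 6. Proof of Theorem B

By (1.1) and Theorem D, it suffices to prove the following.

**Proposition 6.1.** *A set of directions with no $N$-tree is a union of at most $C(n,N)$ lacunary sets of order at most $C(n,N)$, with $\theta_{\sigma,i}=2^{-i}$ throughout.*

Proposition 4.1 allows oblique bases, and finite unions at every stage. We must convert this into the exact definition of [PR]. After splitting the set in two, we may assume that it has no antipodal pairs. All sets of directions below have this property and contain no $N$-tree.

A *shape* is a finite rooted tree with labels in $\{1,\dots,n\}$, such that a vertex labelled $k$ has one child for each pair $\sigma=(a,b)$, $1\le a<b\le k$, and these children have labels at most $k$.

Let $P$ have root label $k$. A set $\Omega$ *has shape $P$* if it lies in a $k$-dimensional subspace with an orthonormal basis for which every segment $\Omega_{\sigma,i}$ has the shape of the subtree at the child $\sigma$. The set need not span that subspace, so the property passes to subsets.

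A class of sets is *$k$-tame* if there is one finite list $P_1,\dots,P_Q$ of shapes, with root labels at most $k$, such that each member can be partitioned into $Q$ possibly empty sets of these respective shapes. We use two closure properties.

* **(T1)** The sets covered by a fixed number of members of finitely many $k$-tame classes form a $k$-tame class. To see this, concatenate the lists.
* **(T2)** If $\mathcal T$ is $k$-tame, so is the class of sets that lie in a $k$-dimensional subspace and whose segments, in some orthonormal basis of it, all belong to $\mathcal T$.

For (T2), partition every segment into $Q$ pieces. Let $q_\sigma(\omega)$ be the number of the piece containing $\omega$ within its $\sigma$-segment. Sort the directions by the vector $(q_\sigma(\omega))_\sigma$. Each resulting set has the shape with root label $k$ and subtrees $P_{q_\sigma}$.

**Lemma 6.2.** *The class of sets whose span has dimension at most $k$ is $k$-tame.*

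*Proof.* Induct on $k$; the case $k=1$ is immediate. Let $\Omega$ lie in a $k$-dimensional subspace $H$. Forms on $H$ extend to $\mathbb R^n$, so $\Omega$ has no $N$-tree in $H$. By Proposition 4.1 it has bounded depth there, and we induct on this depth.

Let $e_1,\dots,e_k$ be the basis in the definition of depth. By the two induction hypotheses, the sets $\Omega\cap\ker e_j$ and $Z_\eta(d)$ belong to a fixed $k$-tame class.

Identify $H$ with its dual. For each permutation $\pi$, apply Gram–Schmidt without normalisation to $e_{\pi(1)},\dots,e_{\pi(k)}$. This gives orthogonal forms
$$u_j^\pi\in e_{\pi(j)}+\operatorname{span}(e_{\pi(1)},\dots,e_{\pi(j-1)}).$$
By (T1), we may discard the sets $\Omega\cap\ker e_j$, and the at most $k\cdot k!$ sets $Z_\eta(d)$ for which $d\cdot e$ is one of the $u_j^\pi$. We claim that each remaining $\omega$ admits a permutation $\pi$ with
$$0<\eta|e_{\pi(j)}(\omega)|\le|u_j^\pi(\omega)|\le2^k|e_{\pi(j)}(\omega)|\qquad(1\le j\le k). \tag{6.1}$$

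The lower bounds hold for every $\pi$, because of what we discarded. For the upper bound we use column pivoting. Put $f_j=e_j/e_j(\omega)$. Choose $\pi$ successively so that $f_{\pi(j)}$ is as far as possible from the span of its predecessors. The corresponding Gram–Schmidt vectors satisfy
$$g_j=f_{\pi(j)}-\sum_{i<j}r_{ji}g_i,\qquad|r_{ji}|=\frac{|\langle f_{\pi(j)},g_i\rangle|}{|g_i|^2}\le1.$$
Thus $|g_j(\omega)|\le2^{j-1}$. Since $u_j^\pi=e_{\pi(j)}(\omega)g_j$, this proves (6.1).

Sort the remaining directions by such a $\pi$, and dissect each class using the normalised basis $u^\pi$. By (6.1), the segments with index $\infty$ are empty. Every other segment lies in a set
$$\{\omega:\ \theta\le|e_a(\omega)/e_b(\omega)|\le C\theta\},\qquad a\ne b,\quad\theta>0,\quad C=C(k,\eta).$$
This set is covered by boundedly many $Z_\eta(d)$: take $d\cdot e=e_a\pm\theta(1+\eta/2)^je_b$ with $1\le(1+\eta/2)^j\le C$. Properties (T1) and (T2) complete the induction. ∎

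*Proof of Proposition 6.1.* By Lemma 6.2, it suffices to show that a set $\Omega$ of shape $P$ is a union of lacunary sets, with their number and order bounded in terms of $P,n,N$. Let $\nu_k$ count the vertices of $P$ labelled $k$. We induct on $(\nu_n,\dots,\nu_1)$ in lexicographic order.

Each vertex $v$ determines a partition of $\Omega$ into *cells*, obtained by taking segments along the path from the root to $v$. Each cell $\Gamma$ comes with a subspace $H_\Gamma$ whose dimension is the label of $v$.

Remove points as follows. Whenever the remaining set meets a cell $\Gamma$, belonging to a vertex $v$, in a nonempty set that does not span $H_\Gamma$, move that intersection into a set $\Omega_v$. Continue, transfinitely if necessary, until no such cell exists. Each cell is used at most once.

The final remainder spans $H_\Gamma$ in every cell that it meets. It is therefore lacunary, of order at most the height of $P$.

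The cells at $v$ are disjoint. So for each of them, $\Omega_v\cap\Gamma$ is either empty or was removed in a single step, and its span has dimension less than the label of $v$. By Lemma 6.2, all these intersections can be partitioned using one list $P_1,\dots,P_Q$ of shapes with smaller root labels.

For fixed $q$, take the union over $\Gamma$ of the $q$-th pieces. It has the shape obtained from $P$ by replacing the subtree at $v$ with $P_q$. This shape comes earlier in the induction, which completes the proof. ∎

## 7. Proof of Theorem C

We work in $\mathbb R^3$, with coordinate forms $X_0,X_1,X_2$, and do not normalise directions. For $q\ne0$, let $[A]_q$ be the $L^2$ norm of the planar maximal operator whose directions are the nonzero images of $A$ in $\mathbb R^3/\mathbb Rq$. This quantity is subadditive in $A$, and uniformly bounded for single points.

If $f,g$ are independent forms vanishing at $q$, then Proposition 3.1 in the plane, with $\eta=\frac12$, gives
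$$[A]_q\le C\Big(1+\sup_{\theta>0}\big[A\cap\{\theta<|f/g|<4\theta\}\big]_q\Big). \tag{7.1}$$
In this section $C$ denotes absolute constants.

**Lemma 7.1.** *For each $N\ge2$ there is a finite set $\Omega_N\subset\{X_0=1\}$ that contains an $N$-tree and satisfies $\sup_q[\Omega_N]_q\le C$.*

*Proof.* Choose distinct integer powers of two $x_t\le1/(2N)$, for $t\in\{0,1\}^N$. The constants in $O(\cdot)$ and $\asymp$ below may depend on $N$ and these numbers, but not on $q$ or on the small parameter $\delta>0$.

For a binary word $v$ of length $|v|\le N$, put
$$L_v=X_2-\sum_{j\le|v|}v_j\delta^j(X_1+jX_0).$$
Let $\omega_t=(1,x_t,z_t)$, with $z_t$ determined by $L_t(\omega_t)=0$, and let $\Omega_N=\{\omega_t\}$. We identify $t$ with $\omega_t$.

If $v$ consists of the first $j-1$ digits of $t$, then
$$\frac{L_v(\omega_t)}{j\delta^j}=t_j(1+x_t/j)+O(\delta).$$
So for small $\delta$, the forms $m=X_0$ and $\ell_v=L_v/(j\delta^j)$ give an $N$-tree.

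Fix $q=(q_0,q_1,q_2)$. If $q_0=q_1=0$, apply (7.1) with $f=X_1$ and $g=X_0$; each set on the right has at most two points. Otherwise normalise $q_0^2+q_1^2=1$. We use the following observation.

$(*)$ *If $L_r(q)\ne0$ and $L_r(\omega_t)=O(\delta^{1/2}|L_r(q)|)$ for all $t\in T$, then $[T]_q\le C$.*

Indeed, the independent forms $X_1-q_1L_r/L_r(q)$ and $X_0-q_0L_r/L_r(q)$ vanish at $q$. Their ratio at $\omega_t$ is $x_t+O(\delta^{1/2})\in[x_t/2,2x_t]$. So each set on the right of (7.1) has at most four points.

The vectors $(j,1)$, $1\le j\le N$, are pairwise independent. Hence $|q_1+jq_0|\asymp1$ for all $j$, with at most one exception $j_0$. If there is an exception, split $\Omega_N$ in two according to the digit $t_{j_0}$, and work in one half.

If two of the remaining words $s,t$ first differ at position $j$, then
$$|L_t(q)-L_s(q)|\asymp\delta^j,\qquad|L_s(\omega_t)|\asymp\delta^j. \tag{7.2}$$
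Choose $s$ among these words to minimise $D=|L_s(q)|$. Let $T_j$ consist of those that first differ from $s$ at position $j$.

For $r\in T_j$, minimality gives $|L_r(q)|\ge\frac12|L_r(q)-L_s(q)|\asymp\delta^j$. Also $L_r(\omega_t)=O(\delta^{j+1})$ for all $t\in T_j$, since $r$ and $t$ share their first $j$ digits. By $(*)$,
$$[T_j]_q\le C. \tag{7.3}$$

We now treat three ranges of $j$.

* **$\delta^j\le\delta^{1/2}D$.** By (7.2), observation $(*)$ with $r=s$ applies to the union of all these $T_j$.
* **$\delta^{1/2}D<\delta^j<\delta^{-1/2}D$.** There is at most one such $j$, and (7.3) applies.
* **$\delta^j\ge\delta^{-1/2}D$.** Use the independent forms
$$f=L_s-L_s(q)(q_0X_0+q_1X_1),\qquad g=q_0X_1-q_1X_0,$$
which vanish at $q$. By (7.2), $|f|\asymp\delta^j$ on $T_j$. The $x_t$ are distinct, so $|g(\omega_t)|\asymp1$ with at most one exception, which we set aside. For small $\delta$, each set $\{\theta<|f/g|<4\theta\}$ then meets at most one of these $T_j$. Hence (7.1) and (7.3) bound their union.

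Adding $s$ and the exceptional point proves the lemma. All smallness conditions on $\delta$ were independent of $q$. ∎

Both conclusions of Lemma 7.1 survive invertible linear maps. We may therefore move $\Omega_N$ into the box
$$\{1\}\times[2^{-N},2\cdot2^{-N}]\times[4^{-N},2\cdot4^{-N}].$$
Let $\Omega=\bigcup_{N\ge2}\Omega_N$. By Theorem D, $M_\Omega$ is unbounded on $L^p$ for every $1<p<\infty$. We claim that $\sup_q[\Omega]_q\le C$.

For a nonzero form $f=\sum f_iX_i$, say that the index $i$ *dominates at $N$* if $|f_i|2^{-iN}>8|f_l|2^{-lN}$ for both $l\ne i$. In that case
$$\tfrac12|f_i|2^{-iN}\le|f|\le3|f_i|2^{-iN}\quad\text{on }\Omega_N.$$
The ratio of two nonzero terms lies in $[\frac18,8]$ for at most seven values of $N$. So some index dominates for all but at most $21$ values of $N$.

For $i=0,1,2$, choose a nonzero form $f^{(i)}$ that vanishes at $q$ and has zero $i$-th coefficient. Set aside the at most $63$ blocks $\Omega_N$ at which one of these forms has no dominating index. For any other $N$, let $i$ dominate for $f^{(0)}$, and let $l$ dominate for $f^{(i)}$. Then $l\ne i$, so these two forms are independent.

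Sort the blocks by the pair $(i,l)$. Within one class, $|f^{(0)}/f^{(i)}|$ is within a factor $6$ of $c\,2^{(l-i)N}$ on $\Omega_N$, with $c>0$ independent of $N$. Each set on the right of (7.1) therefore meets boundedly many blocks of that class. Lemma 7.1 now proves the claim.

Thus the maximal operators of all planar linear images of $\Omega$ are uniformly bounded on $L^2$. By Theorem D, there is one $N_0$ such that none of these images contains an $N_0$-tree. By Proposition 6.1 they are uniformly lacunary, so $\Omega\in\mathsf{Lsh}(3)$.

For $n>3$, embed $\mathbb R^3$ in $\mathbb R^n$. The trees persist, and every shadow is a linear image of $\Omega$ of rank at most two. This proves Theorem C. ∎
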